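\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage{microtype}
\usepackage[shortlabels]{enumitem}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\subset}{\subseteq}
\renewcommand{\supset}{\supseteq}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Fbar}{\overline{\mathbf{F}}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\avg}{\mathbf{E}}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}

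\begin{document}

\title[A short proof for growth in linear groups]
{A short proof of the structure theorem for growth in linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Eberhard, Murphy, Pyber, and Szab\'o proved Helfgott's conjecture that a finite
symmetric set $A\subset\GL_n(\F)$ with $|A^3|\le K|A|$ lies in $K^{O_n(1)}$ cosets
of a normal subgroup of $\gen A$ which is nilpotent of step at most $n-1$ modulo a
finite group $H\subset A^{O_n(1)}$. We give a short proof, by counting regular
elements in the Cartan subgroups of a single algebraic group. The proof does not
use the Product Theorem, sum-product estimates, or the representation theory of
finite simple groups. It also gives more: $A^3$ contains a coset of $H$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Statement of results}

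This paper concerns finite sets of matrices that are \emph{$K$-tripling}, meaning
that $|A^3|\le K|A|$. Breuillard, Green, and Tao~\cite{BGT} showed that in any
group such a set lies in $O_K(1)$ cosets of a finite-by-nilpotent subgroup.
Helfgott conjectured that in $\GL_n$ the dependence on $K$ is polynomial, and this
was proved over all fields by Eberhard, Murphy, Pyber, and
Szab\'o~\cite[Theorem~1.2]{EMPS}. We give a new proof of their theorem, in the
following stronger form. As in \cite{EMPS}, $\Lie^*(p)$ denotes the class of
finite (possibly empty) direct products of finite simple groups of Lie type in
characteristic $p$.

\begin{theorem}\label{thm:main}
Let $n\ge2$ and $K\ge2$, and let $\F$ be a field of characteristic $p\ge0$.
Suppose $G\le\GL_n(\F)$ is generated by a finite nonempty symmetric $K$-tripling
set $A$. Then $G$ has normal subgroups $H\le\Gamma$ such that
\begin{enumerate}[(1)]
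\item $A$ meets at most $K^{O_n(1)}$ cosets of $\Gamma$;
\item $\Gamma/H$ is nilpotent of step at most $n-1$;
\item $A^3$ contains a coset of $H$, and hence $H\subset A^6$;
\item if $p=0$ then $H=1$, while if $p>0$ then $H/P$ is a $p$-group for some
perfect soluble-by-$\Lie^*(p)$ normal subgroup $P$ of $H$.
\end{enumerate}
\end{theorem}

\begin{remark}\leavevmode
\begin{enumerate}[(a)]
\item In place of (3), the theorem in \cite{EMPS} says that $H\subset A^{O_n(1)}$
and that $P$ lies in a translate of $A^3$. Both follow from (3).
\item For $n=1$ the bound on the step must be read as $1$, as geometric
progressions show. Then $\Gamma=G$ and $H=1$ will do.
\item If $G$ is a nonabelian finite simple group, (1)--(3) say that
$|A|\le K^{O_n(1)}$ or $A^3=G$. This is the Product Theorem of \cite{BGT-linear}
and \cite{PS} for symmetric sets, so that theorem is reproved here too.
\end{enumerate}
\end{remark}

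The proof of (1)--(3) assumes only Ruzsa's triangle inequality and textbook
algebra. For (4) we also quote the Larsen--Pink theorem on finite linear groups.
Nothing depends on the classification of finite simple groups.

\subsection{Relation to previous literature}

Before \cite{EMPS}, the conjecture was known in characteristic
zero~\cite{BGT-linear} and over prime fields, by work of Gill and
Helfgott~\cite{GH} together with work of Pyber and Szab\'o.

The proof in \cite{EMPS} has two halves. The first reduces to soluble groups. It
starts from the Product Theorem and the Weisfeiler--Larsen--Pink theorem, uses
several results on finite simple groups (minimal degrees, Schur multipliers,
covering by conjugacy classes, commutator width), and lifts through the soluble
radical by an ``affine conjugating trick''. The second half passes from soluble to
nilpotent groups. It uses a trigonalization theorem for sections, the sum-product
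type theorem of \cite{GH}, a growth estimate for bilinear maps, and further
arguments to restore normality. Of these ingredients we keep only the
Larsen--Pink theorem. Our group $\Gamma$ is chosen once, and is normal from the
start.

Several ideas below are borrowed. The reduction to finite fields, and the use of a
soluble supplement in Section~\ref{sec:structure}, follow \cite{EMPS}. Showing
that the tori ``involved'' in $A$ are closed under conjugation is the pivoting
argument of \cite{BGT-linear,PS}, which grew out of Helfgott's
work~\cite{H-SL2,H-SL3}. This is the closest precedent for our method, and
\cite{PS} already applies it to groups that are not semisimple. Placing a set
generically in an algebraic group is an idea found in \cite{LP,Hr}; compare also
the notion of weak general position in \cite{BDZ}. Lemma~\ref{lem:escape} is a
linear case of escape from subvarieties~\cite{EMO}. Counting the elements of a
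finite linear group torus by torus goes back to Jordan (see \cite{Br}) and is used
in \cite{LP}. The analogous count for nilpotent subgroups is familiar in groups of
finite Morley rank~\cite{Ja}. The last step is a relative version of Gowers's
trick~\cite{Go,NP}.

Three points appear to be new. Lemma~\ref{lem:gap} allows pivoting in any
connected group without the dimensional inequalities on which
\cite{BGT-linear,PS} rest. Lemma~\ref{lem:weyl} extracts quasirandomness from the
same count. Proposition~\ref{prop:descent} then treats the reductive quotient and
the unipotent layers by one argument.

\subsection{Outline of the paper}

Sections~\ref{sec:notation} and~\ref{sec:toolbox} collect notation and standard
facts, and Section~\ref{sec:finitization} reduces the theorem to finite fields.

In Section~\ref{sec:generic} we use linear algebra to find a connected algebraic
group $\GG$, normalized by $G$, such that $A$ meets few cosets of $\GG$ and
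$B=A^2\cap\GG$ does not concentrate on any hypersurface of degree $n^2$. The
groups in the theorem are
\[
\Gamma=G\cap\GG,\qquad H=\gamma_n(\Gamma),
\]
so (1) and (2) hold by construction. Section~\ref{sec:cartan} shows that if $B$
contains one regular element of a Cartan subgroup $C$, then nearly all of $B\cap C$
is regular.

In Section~\ref{sec:part1} we deduce that every nontrivial irreducible character
of $H$ has large degree or a large orbit under $B$, and we prove (4). In
Section~\ref{sec:part2} we pivot, show in $n$ steps that $BH$ is not much larger
than $B$, and prove (3).

\section{Notation}\label{sec:notation}

We put $x^y=y^{-1}xy$ and $[x,y]=x^{-1}x^y$, so that $[xy,z]=[x,z]^y[y,z]$. For
sets, $Y^X=\{y^x:y\in Y,\ x\in X\}$, and $X^k$ is the $k$-fold product set. For a
subgroup $L$, the number of left cosets of $L$ meeting $X$ is $|XL/L|$, and
$[L,t]$ is the group generated by all $[x,t]$ with $x\in L$. We write $L'$ for the
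derived subgroup and $\gamma_1(L)=L,\gamma_2(L),\dots$ for the lower central
series. The symbol $\avg$ denotes a uniform average.

All implied constants depend on $n$ alone. We write $x\ll y$ for $x\le O_n(1)\,y$
and $x\lesssim y$ for $x\le K^{O_n(1)}y$. Since $K\ge2$, the first relation
implies the second.

\section{Toolbox}\label{sec:toolbox}

\subsection{Basic arithmetic combinatorics}

This material is standard; see \cite[Sections~3 and~4]{H-survey}. For finite sets
$X,Y$ and a subgroup $L$,
\begin{equation}\label{eq:orbit}
|XL/L|\,|Y\cap L|\le|XY|,\qquad |X|\le|XL/L|\,|X^{-1}X\cap L|.
\end{equation}
Indeed, for $x\in X$ the coset $xL$ contains $x(Y\cap L)$, and it contains at most
$|X^{-1}X\cap L|$ elements of $X$. If $X$ is nonempty, symmetric, and
$K$-tripling, then for $k\ge2$
\begin{equation}\label{eq:tripling}
\frac{|X^k|}{|X|}\le K^k,\qquad
\frac{|X^k\cap L|}{|X^2\cap L|}\le K^k,\qquad
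\frac{|X^kL/L|}{|XL/L|}\le K^k.
\end{equation}
To see this, note that each ratio is at most $|X^{k+2}|/|X|$ by \eqref{eq:orbit},
and iterate Ruzsa's triangle inequality in the form
$|X||X^{j+1}|\le|X^j||X^3|$.

\subsection{Algebraic groups}

Let $\Fbar$ be the algebraic closure of a finite field of characteristic $p$. An
element of $\GL_n(\Fbar)$ is semisimple if its order is prime to $p$, and
unipotent if its order is a power of $p$. The semisimple part $g_s$ and the
unipotent part of an element $g$ are powers of $g$. A group $U$ of unipotent
matrices is conjugate to a unitriangular group, so $\gamma_n(U)=1$.

Let $\GG\le\GL_n(\Fbar)$ be closed and connected, with unipotent radical
$R_u(\GG)$. A \emph{Cartan subgroup} is the centralizer in $\GG$ of a maximal
torus. We use the following facts (see \cite[11.3, 11.10, 12.1, 13.17]{Borel}).
\begin{enumerate}[(i)]
\item The maximal tori of $\GG$ are conjugate, and every semisimple element of
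$\GG$ lies in one of them.
\item If $T$ is a maximal torus, then $C=C_\GG(T)$ equals $T\times Q$, where
$Q=C\cap R_u(\GG)$. In particular $\gamma_n(C)=1$ when $n\ge2$.
\end{enumerate}
We also use a weak form of B\'ezout's theorem: a subset of $\GL_n(\Fbar)$ cut out
by polynomials of degree at most $n^2$ has $O_n(1)$ irreducible components (see
\cite[Example~12.3.1]{Fulton}).

\subsection{Finite groups}

\begin{lemma}[coprime action, see {\cite[(18.7), (24.6)]{Asch}}]
\label{lem:coprime}
Let $t$ be an automorphism of a finite $p$-group $V$, of order prime to $p$. If
$N$ is a $t$-invariant normal subgroup and $V/N$ is abelian, then
\[
V/N=C_{V/N}(t)\times[V/N,t],\qquad C_{V/N}(t)=C_V(t)N/N.
\]
\end{lemma}

\begin{theorem}[Larsen--Pink {\cite[Theorem~0.2]{LP}}]\label{thm:LP}
A finite subgroup $S$ of $\GL_n$ over a field of characteristic $p>0$ has normal
subgroups $S_3\le S_2\le S_1$ such that $[S:S_1]\ll1$, $S_1/S_2\in\Lie^*(p)$,
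$S_2/S_3$ is abelian, and $S_3$ is a $p$-group.
\end{theorem}

\section{Finitization}\label{sec:finitization}

We use the fact behind Mal'cev's residual finiteness theorem: given finitely many
nonzero elements of a finitely generated integral domain, some homomorphism to a
finite field kills none of them (see \cite[Chapter~4]{Weh}).

\begin{proposition}
It suffices to prove Theorem~\ref{thm:main} for finite fields.
\end{proposition}

\begin{proof}
Apply this fact to the ring generated by the entries of the elements of $A$. For
each $j\ge12$ we get a finite field $\mathbf K_j$ and a homomorphism
$\pi_j\colon G\to\GL_n(\mathbf K_j)$ that is injective on $(A\cup\{1\})^j$. If
$p>0$ then $\mathbf K_j$ has characteristic $p$. If $p=0$ we arrange that
$j!\ne0$ in $\mathbf K_j$.

Let $H_j\le\Gamma_j$ be given by the theorem for the $K$-tripling set $\pi_j(A)$.
As $A$ is finite, we may restrict $j$ to an infinite set on which
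$A^2\cap\pi_j^{-1}(\Gamma_j)$ is constant and
\[
H_j=\pi_j(H),\qquad \pi_j(xH)\subset\pi_j(A^3)
\]
for a fixed set $H\subset A^6$ and a fixed $x\in A^3$. By injectivity, $H$ is a
normal subgroup of $G$ isomorphic to $H_j$, and $xH\subset A^3$.

Put $\Gamma=\bigcap_j\pi_j^{-1}(\Gamma_j)$, a normal subgroup containing $H$. Two
elements of $A$ are congruent modulo $\Gamma$ exactly when their images are
congruent modulo $\Gamma_j$, which gives (1). If $y\in\gamma_n(\Gamma)$ then
$\pi_j(y)\in\pi_j(H)$ for arbitrarily large $j$, so $y\in H$. This gives (2). If
$p>0$ then (4) is inherited from $H_j$. If $p=0$ and $H\ne1$, then (4) for $H_j$
shows that the characteristic of $\mathbf K_j$ divides $|H|$, which is impossible
for large $j$.
\end{proof}

From now on $\F$ is finite, and therefore so is $G$.

\section{Generic sets}\label{sec:generic}

By a \emph{form} we mean a homogeneous polynomial of degree $n^2$ over $\Fbar$ in
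the entries of an $n\times n$ matrix. The representation
$\rho(g)=g^{\otimes n^2}$ takes values in a matrix algebra of dimension
\[
d=n^{2n^2},
\]
and the forms are exactly the linear functions of $\rho(g)$. The \emph{span} of a
set $X\subset\GL_n(\Fbar)$ will mean the linear span of $\rho(X)$, and the
\emph{rank} of $X$ is the dimension of its span. Rank is invariant under left and
right translation.

\begin{definition}
Let $\GG\le\GL_n(\Fbar)$ be closed and connected. A form is \emph{proper} if it
does not vanish identically on $\GG$. A finite nonempty set $X\subset\GG$ is
\emph{$\eps$-generic} if every proper form has at most $\eps|X|$ zeros in $X$.
\end{definition}

\begin{lemma}\label{lem:transfer}
If $X$ is $\eps$-generic and a proper form $f$ vanishes on a finite set
$Y\subset\GG$, then $|Y|\le\eps|YX^{-1}|$. In particular, a finite subgroup of
$\GG$ containing an $\eps$-generic set is $\eps$-generic.
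\end{lemma}

\begin{proof}
If $z=yx^{-1}$ with $y\in Y$ and $x\in X$, then $x$ is a zero of the proper form
$g\mapsto f(zg)$. So each $z$ has at most $\eps|X|$ such expressions.
\end{proof}

\begin{proposition}\label{prop:envelope}
Let $R\ge K$ be sufficiently large in terms of $n$. There is a closed connected
group $\GG\le\GL_n(\Fbar)$, normalized by $G$, such that
$|A\GG/\GG|\le R^{O_n(1)}$ and $A^2\cap\GG$ contains a $1/R$-generic set.
\end{proposition}

\begin{proof}
Let $w_j|A|$ be the largest size of a subset of $A$ of rank at most $j$. Thus
$w_0=0$ and $w_d=1$. Take the largest $j\in\{1,\dots,d\}$ with
$w_{j-1}\le(w_j/R)^7$, and put $M=R/w_j$. For $j<i\le d$ we have
$R/w_{i-1}\le(R/w_i)^8$, so $R\le M\le R^{8^d}$. By the choice of $j$,
\begin{equation}\label{eq:lowrank}
|A\cap Y|\le M^{-7}|A|\quad\text{whenever $Y$ has rank less than $j$.}
\end{equation}
Choose $X\subset A$ of size $w_j|A|$ whose span $E$ has dimension $j$, and let
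\[
S=\{g\in\GL_n(\Fbar):\rho(g)E=E\}.
\]

Suppose $a_1,\dots,a_m\in A$ lie in distinct left cosets of $S$. The sets
$a_iX\subset A^2$ have distinct spans, so their pairwise intersections have rank
less than $j$. These intersections are translates of subsets of $A$, so
\eqref{eq:lowrank} gives
\[
K\ge|A^2|/|A|\ge mR/M-m^2M^{-7}.
\]
This is false for $m=\lfloor M^2\rfloor$. Hence $|AS/S|\le M^2$.

Let $F$ be the span of $S$. Then $FE\subset E$, so
$S=\{g\in\GL_n(\Fbar):\rho(g)\in F\}$. Also $\dim F\le j$, because $E$ contains an
invertible matrix. For $a\in A$, \eqref{eq:tripling} gives
\[
|AS^a/S^a|\le|A^2S/S|\le K^2M^2\le M^4.
\]
So $A$ meets at most $M^6$ left cosets of $S\cap S^a$, and by \eqref{eq:lowrank}
this group has rank at least $j$. Since $S$ and $S^a$ have rank at most $j$, they
have the same span, and therefore $S^a\le S$. As $A$ is symmetric, $G$
normalizes $S$.

Let $\GG$ be the identity component of $S$, which $G$ also normalizes. Since $S$ is
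cut out by forms, B\'ezout's theorem gives $[S:\GG]\le R\le M$. Hence
$|A\GG/\GG|\le M^3$, and for some $a\in A$ the set $X_0=a^{-1}A\cap\GG$ has at
least $M^{-3}|A|$ elements. The zeros in $\GG$ of a proper form span a proper
subspace of $F$. By \eqref{eq:lowrank}, at most $M^{-7}|A|\le|X_0|/R$ of them lie
in $X_0$.
\end{proof}

\section{Cartan subgroups}\label{sec:cartan}

In this section $\GG\le\GL_n(\Fbar)$ is any closed connected subgroup.

\subsection{Regular elements}

Let $C=T\times Q$ be a Cartan subgroup. Diagonalize $T$, and extend its diagonal
entries to homomorphisms $\chi_1,\dots,\chi_n\colon C\to\Fbar^\times$ that are
trivial on $Q$. The eigenvalues of $g\in C$ are the $\chi_i(g)$. We call the
nontrivial ratios $\alpha=\chi_i/\chi_j$, listed with multiplicity, the
\emph{roots} of $C$. The number $r$ of ordered pairs $(i,j)$ with $\chi_i=\chi_j$
does not depend on $C$.

If a matrix $g$ has eigenvalues $\mu_1,\dots,\mu_n$, then the operator
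$x\mapsto gx-\lambda xg$ on $n\times n$ matrices has determinant
\[
\prod_{i,j}(\mu_i-\lambda\mu_j)=\sum_k e_k(g)(1-\lambda)^k,
\]
where the $e_k$ are forms. For $\lambda\in\Fbar$ define the form
$f_\lambda=\sum_{k\ge r}(1-\lambda)^{k-r}e_k$. Its value at $g$ depends only on
the eigenvalues of $g$, and for every Cartan subgroup $C$
\begin{equation}\label{eq:flambda}
f_\lambda(g)=\det(g)^n\prod_{\alpha}(\alpha(g)-\lambda)\qquad(g\in C).
\end{equation}
Every $f_\lambda$ is proper, since the roots are nonconstant on the irreducible
variety $T$.

Call $g\in\GG$ \emph{regular} if $f_1(g)\ne0$, and \emph{singular} otherwise. Thus
$g\in C$ is singular exactly when some root is trivial at $g$. A regular element
need not be semisimple. Regularity is preserved by $g\mapsto g_s$ and by
conjugation by the normalizer of $\GG$. We say that $C$ is \emph{involved} in a
set $X$ if $X\cap C$ contains a regular element.

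\begin{lemma}\label{lem:regular}
Let $C$ be a Cartan subgroup.
\begin{enumerate}[(1)]
\item A regular element $g$ lies in exactly one Cartan subgroup, namely
$C_\GG(g_s)$.
\item $[N_\GG(C):C]\le n!$.
\item If $X\subset\GG$ is finite, nonempty, and symmetric, and $Y\subset C$ is a
finite set of regular elements, then
\[
|Y^X|\ge\frac{|X||Y|}{n!\,|X^2\cap C|}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If a maximal torus $T$ contains $g_s$, then distinct characters $\chi_i$ differ
at $g_s$. So $g_s$ and $T$ have the same eigenspaces, and hence the same
centralizer. Such a torus exists, and the maximal torus of any Cartan subgroup
containing $g$ is one.

(2) The normalizer of $C$ normalizes $T$, the set of semisimple elements of $C$. It
therefore permutes the eigenspaces of $T$, and the kernel of this action is $C$.

(3) The set $X$ meets at least $|X|/|X^2\cap C|$ right cosets of $C$. By (2), at
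most $n!$ of these cosets give the same conjugate $C^x$. By (1), $Y^x$ and
$Y^{x'}$ are disjoint when $C^x\ne C^{x'}$.
\end{proof}

\subsection{From one regular element to nearly all}

\begin{lemma}[escape]\label{lem:escape}
Suppose $X\subset\GG$ contains $1$ and a regular element. Then there is a set
$\Omega\subset X^d$ with $|\Omega|\le d$ such that $\Omega x$ contains a regular
element for every $x\in X$.
\end{lemma}

\begin{proof}
The spans of $X^0\subset X^1\subset\cdots$ increase strictly until they become
constant. So the span $E$ of $X^d$ satisfies $E\rho(x)=E$ for all $x\in X$. Choose
$\Omega\subset X^d$ so that $\rho$ maps it bijectively to a basis of $E$. Each
$\Omega x$ then has span $E$, and $f_1$ is a nonzero linear function on $E$.
\end{proof}

The next lemma drives the whole proof. If a root took one value too often on
$X\cap C$, conjugation would spread that eigenvalue ratio over a large part of a
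power of $X$, which genericity forbids.

\begin{lemma}\label{lem:gap}
Let $X\subset\GG$ be a finite symmetric set containing $1$ and an $\eps$-generic
set. If $C$ is involved in $X$, then the number of singular elements of $X\cap C$
is
\[
\ll\eps\,\frac{|X^{d+4}|}{|X|}\,|X^2\cap C|.
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:escape} to $X\cap C$ to get $\Omega\subset X^d\cap C$. If
$x\in X\cap C$ is singular, then $\alpha(x)=1$ for some root $\alpha$, and
$\omega x$ is regular for some $\omega\in\Omega$. So $\omega x$ belongs to
\[
Y=\{y\in X^{d+1}\cap C: y\text{ is regular and }\alpha(y)=\alpha(\omega)\}.
\]
There are at most $dn^2$ pairs $(\omega,\alpha)$, so it is enough to bound each
$|Y|$. By \eqref{eq:flambda}, the proper form $f_{\alpha(\omega)}$ vanishes on $Y$,
and hence on $Y^X\subset X^{d+3}$. Lemmas~\ref{lem:regular}(3)
and~\ref{lem:transfer} now give
\[
\frac{|X||Y|}{n!\,|X^2\cap C|}\le|Y^X|\le\eps|X^{d+4}|.\qedhere
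\]
\end{proof}

For subgroups this leads to an approximate Weyl integration formula, which we
apply to a character.

\begin{lemma}\label{lem:weyl}
Let $C$ be involved in a finite subgroup $\Delta\le\GG$.
\begin{enumerate}[(1)]
\item The $\Delta$-conjugates of $C$ together contain $\gg|\Delta|$ regular
elements of $\Delta$.
\item Suppose $\Delta$ is $\eps$-generic. If a complex representation of $\Delta$
has a vector fixed by $\Delta\cap C$ but not by $\Delta$, then its degree is
$\gg1/\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Lemma~\ref{lem:escape}, at least $|\Delta\cap C|/d$ elements of
$\Delta\cap C$ are regular. Apply Lemma~\ref{lem:regular}(3) with $X=\Delta$.

(2) Passing to an invariant complement of the fixed space, assume that $\Delta$
fixes no nonzero vector. Let $\psi$ be the character, and let $C_1,\dots,C_k$ be
the Cartan subgroups involved in $\Delta$. They partition the regular elements of
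$\Delta$, so $\sum_i|\Delta\cap C_i|\le d|\Delta|$ by the proof of (1). Singular
elements make up a proportion at most $\eps$ of $\Delta$, and by
Lemma~\ref{lem:gap} a proportion $O_n(\eps)$ of each $\Delta\cap C_i$. Therefore
\[
0=\sum_{g\in\Delta}\psi(g)
=\sum_{i=1}^k\ \sum_{g\in\Delta\cap C_i}\psi(g)+O_n\bigl(\eps\psi(1)|\Delta|\bigr).
\]
The inner sum is $|\Delta\cap C_i|$ times the dimension of the fixed space of
$\Delta\cap C_i$. It is always nonnegative, and it is at least $|\Delta\cap C_i|$
when $C_i$ is $\Delta$-conjugate to $C$. By (1) the double sum is $\gg|\Delta|$,
so $\eps\psi(1)\gg1$.
\end{proof}

\section{Main proof part 1: quasirandomness}\label{sec:part1}

Let $R=K^c$, where $c=c(n)$ is large. No implied constant below depends on $c$. The
phrase ``$R$ is large'' means that $R$ exceeds some quantity $K^{O_n(1)}$. It is
invoked $O_n(1)$ times, so a single choice of $c$ suffices.

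Take $\GG$ from Proposition~\ref{prop:envelope}, and set
\[
\Gamma=G\cap\GG,\qquad H=\gamma_n(\Gamma),\qquad B=A^2\cap\GG.
\]
Then $\Gamma$ and $H$ are normal in $G$, and $|A\Gamma/\Gamma|\le R^{O_n(1)}$. So
parts (1) and (2) of Theorem~\ref{thm:main} hold once $c$ is fixed. The set $B$ is
symmetric, contains $1$, and is $K^6$-tripling by \eqref{eq:tripling}. It contains
a $1/R$-generic set $X_0$. By Lemma~\ref{lem:transfer}, $\Gamma$ is
$1/R$-generic.

\subsection{Characters of \texorpdfstring{$H$}{H}}

\begin{lemma}\label{lem:frattini}
If $t\in\Gamma$ is regular and semisimple, then $H=[H,t]$.
\end{lemma}

\begin{proof}
Let $C=C_\GG(t)$, $D=\Gamma\cap C$, and $M=[\Gamma,t]$. The group $M$ is normal in
$\Gamma$, and so is $M\gen t$, since $t$ is central modulo $M$. Every
$\Gamma$-conjugate of $C$ is therefore involved in $M\gen t$. By
Lemmas~\ref{lem:weyl}(1) and~\ref{lem:regular}(1), these conjugates fall into
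$O_n(1)$ orbits under $M\gen t$. The number of orbits is $[\Gamma:MN_\Gamma(C)]$,
so $[\Gamma:MD]\ll1$ by Lemma~\ref{lem:regular}(2).

In the permutation representation on $\Gamma/MD$, the trivial coset is fixed by
$D$. As $R$ is large, Lemma~\ref{lem:weyl}(2) shows that it is fixed by $\Gamma$.
Thus $\Gamma=DM$. Since $\gamma_n(D)=1$, we get $H\le M$. Since $D$ centralizes
$t$, we get $M=[DM,t]=[M,t]$, and iterating gives $M\le H$.
\end{proof}

The group $G$ acts on the irreducible complex characters of $H$ by
$(g\cdot\theta)(h)=\theta(h^g)$.

\begin{proposition}\label{prop:quasirandom}
Every nontrivial irreducible character $\theta$ of $H$ satisfies
\[
\theta(1)\,|B\cdot\theta|\gg R^{1/4}.
\]
\end{proposition}

\begin{proof}
Let $\Delta\ge H$ be the stabilizer of $\theta$ in $\Gamma$, and put
$\eps=|B\cdot\theta|/R$. We may assume $\eps<1$. Some coset $x\Delta$ contains at
least $|X_0|/|B\cdot\theta|$ elements of $X_0$. Then $x^{-1}X_0\cap\Delta$ is
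$\eps$-generic, and hence so is $\Delta$. In particular $\Delta$ contains a regular
element. Let $t\in\Delta$ be its semisimple part, and let $C=C_\GG(t)$.

Let $I\cong M_{\theta(1)}(\CC)$ be the simple ideal of $\CC H$ belonging to
$\theta$, and let $\sigma$ be the conjugation representation of $\Delta$ on $I$.
Suppose $\sigma(t)$ commutes with $\sigma(\Delta)$. Then $H=[H,t]$ acts trivially
on $I$, so $I$ is commutative and $\theta$ is linear. As $t$ fixes $\theta$, it
follows that $\theta$ is trivial on $[H,t]=H$, a contradiction.

So, under the conjugation action of $\Delta$ on $\End(I)$, the vector $\sigma(t)$
is fixed by $\Delta\cap C$ but not by $\Delta$. Lemma~\ref{lem:weyl}(2) gives
$\theta(1)^4\gg R/|B\cdot\theta|$.
\end{proof}

\begin{corollary}[mixing]\label{cor:mixing}
Let $\pi$ be a unitary representation of $G$, and let $u,w$ be vectors orthogonal
to all $H$-fixed vectors. For every $X\subset G$,
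\[
\sum_{x\in X}|\langle\pi(x)u,w\rangle|^2\ll R^{-1/4}\,|XBH|\,\|u\|^2\|w\|^2.
\]
\end{corollary}

\begin{proof}
We may assume $X=XH$. Split $u=\sum u_\theta$ and $w=\sum w_\theta$ into
$H$-isotypic components; only nontrivial $\theta$ occur. The operator $\pi(x)$
carries the $\theta$-isotypic subspace to the $(x\cdot\theta)$-isotypic subspace.
So the Schur orthogonality relations give
\[
\avg_{h\in H}|\langle\pi(xh)u,w\rangle|^2
\le\sum_\theta\frac{\|u_\theta\|^2\|w_{x\cdot\theta}\|^2}{\theta(1)}.
\]
Fix $\theta,\psi$ and let $Y=\{x\in X:x\cdot\theta=\psi\}$. For $b\in B$, every
element of $Yb^{-1}\subset XB$ sends $b\cdot\theta$ to $\psi$. So $XB$ contains
$|B\cdot\theta|$ disjoint translates of $Y$, and $|Y|\le|XB|/|B\cdot\theta|$. Now
sum the displayed inequality over $x\in X$ and apply
Proposition~\ref{prop:quasirandom}.
\end{proof}

\subsection{Structure of \texorpdfstring{$H$}{H}}\label{sec:structure}

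\begin{proof}[Proof of Theorem~\ref{thm:main}(4)]
We first show that $H\le\Delta'$ for every subgroup $\Delta\le\Gamma$ of index
$O_n(1)$. Induce a linear character $\psi$ of $\Delta$ to $\Gamma$. By Clifford's
theorem, each constituent $\theta$ of the restriction to $H$ has
$\theta(1)|\Gamma\cdot\theta|\le[\Gamma:\Delta]$. As $R$ is large, $\theta$ is
trivial by Proposition~\ref{prop:quasirandom}. So $H$ lies in the kernel of the
induced representation, and hence in $\ker\psi$. Intersecting over $\psi$ gives
$H\le\Delta'$.

Let $P\le H$ be the last term of the derived series of $\Gamma$, so that $P$ is
perfect. Apply Theorem~\ref{thm:LP} to $\Gamma$. By the first paragraph
$P\le\Gamma_1$. The group $P\cap\Gamma_2$ is soluble, and $P/(P\cap\Gamma_2)$ is
isomorphic to a normal subgroup of $\Gamma_1/\Gamma_2$, so it is in $\Lie^*(p)$.

Finally, let $S\le\Gamma$ be minimal subject to $\Gamma=PS$. By minimality,
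$P\cap S$ lies in every maximal subgroup of $S$. It is thus contained in the
Frattini subgroup, which is nilpotent. Since $S/(P\cap S)\cong\Gamma/P$, the group
$S$ is soluble. So when Theorem~\ref{thm:LP} is applied to $S$ we have $S_1=S_2$,
and $S_1'\le S_3$. The first paragraph with $\Delta=PS_1$ gives $H\le PS_3$. Hence
$H/P$ is a $p$-group.
\end{proof}

\section{Main proof part 2: covering \texorpdfstring{$H$}{H}}\label{sec:part2}

\subsection{Pivoting}

\begin{lemma}\label{lem:pivot}
If $C$ is involved in $B$ and $g\in G$, then at least half the elements of
$B\cap C^g$ are regular. In particular $C^g$ is involved in $B$.
\end{lemma}

\begin{proof}
The second assertion follows from the first, as $1\in B\cap C^g$. Every element of
$G$ is a nonempty word in $A$, so by induction we may assume $g\in A$. Put
$X=A^4\cap\GG\supset B$. By \eqref{eq:tripling}, $|X^{d+4}|\lesssim|X|$.
Conjugation by $g^{-1}$ takes the singular elements of $B\cap C^g$ to singular
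elements of $X\cap C$. By Lemma~\ref{lem:gap} and \eqref{eq:tripling}, their
number is
\[
\lesssim R^{-1}|A^8\cap C|\le R^{-1}|A^{10}\cap C^g|\lesssim R^{-1}|B\cap C^g|.
\]
As $R$ is large, the lemma follows.
\end{proof}

Let $U=\Gamma\cap R_u(\GG)$. Define $U_0=\Gamma$ and $U_i=\gamma_i(U)$ for
$i\ge1$. These subgroups are normal in $G$, and they satisfy $[U_i,U]\le U_{i+1}$
and $U_n=1$. Fix $0\le i<n$, and write
\[
V=U_i,\qquad N=U_{i+1},\qquad m=3\cdot2^n.
\]
Given a Cartan subgroup $C=T\times Q$, we write $D=\Gamma\cap C$ and $Z=V\cap C$.
Since $\Gamma$ contains the Jordan parts of its elements,
$D=(\Gamma\cap T)\times(U\cap C)$, and the first factor is central in $D$. Hence
\begin{equation}\label{eq:central}
D'\le U,\qquad[Z,D]\le[V,U]\le N.
\end{equation}
Pivoting shows that a power of $B$ fills much of $V$, up to the group $ZN$.

\begin{lemma}\label{lem:layer}
There are a Cartan subgroup $C$ involved in $B$ and a set $Y\subset B^m\cap V$ such
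that $|ZYN|\gtrsim|V|$.
\end{lemma}

\begin{proof}
Since $B$ contains a regular element, some Cartan subgroup is involved in $B$.
Among its $V$-conjugates choose $C$ with $|B\cap C|$ least, and put $E=B\cap DV$.
There are at least $[V:Z]/n!$ conjugates $C^v$ with $v\in V$. Each $B\cap C^v$ lies
in $E$, and by Lemma~\ref{lem:pivot} it has at least $|B\cap C|/2$ regular
elements. Distinct conjugates share no regular element, so
$|E|\gg[V:Z]\,|B\cap C|$.

A coset $Dx$ contains at most $|A^4\cap C|\lesssim|B\cap C|$ elements of $E$. So
$E$ meets $\gtrsim[V:Z]$ such cosets. Each of them lies in $DV$, and so meets $V$
in $|Z|$ elements. Thus
\begin{equation}\label{eq:DE}
|DE\cap V|\gtrsim|V|.
\end{equation}
If $i=0$ then $Z=D$, and we take $Y=E$.

Suppose $i\ge1$. Fix a regular $g\in B\cap C$, let $\phi(x)=[x,g]$, and take
$Y=\phi^n(E)\subset B^m$. For $x\in D$ and $v\in V$ we have $[x,g]\in U$ by
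\eqref{eq:central}, so
\[
\phi(xv)=[x,g]^v[v,g]\equiv\phi(x)\phi(v)\pmod N.
\]
Iterating and using $\gamma_n(D)=1$, we get $\phi^n(xv)\equiv\phi^n(v)\pmod N$.
Hence $Y\subset V$ and $YN=\phi^n(DE\cap V)N$.

The unipotent part of $g$ lies in $U$, so $g$ acts on the abelian $p$-group $V/N$
as $t=g_s$ does. Also $C_V(t)=Z$ by Lemma~\ref{lem:regular}(1). By
Lemma~\ref{lem:coprime}, $\phi$ induces an endomorphism of $V/N$ with kernel
$ZN/N$ and image $W=[V/N,t]$, and $V/N=(ZN/N)\times W$. So $\phi^n$ induces a
homomorphism from $V$ onto $W$. Now \eqref{eq:DE} shows that $YN/N$ is a subset of
$W$ of size $\gtrsim|W|$, whence $|ZYN|\gtrsim|V|$.
\end{proof}

\subsection{Descent}

The factor $Z$ in Lemma~\ref{lem:layer} is abelian modulo $N$. It therefore acts on
its eigenvectors by phases, and phases do not affect the sum in
Corollary~\ref{cor:mixing}. This observation takes us from $V$ down to $N$.

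\begin{proposition}\label{prop:descent}
If $|BHV|\lesssim|BV|$, then $|BHN|\lesssim|BN|$.
\end{proposition}

\begin{proof}
Take $C$ and $Y$ from Lemma~\ref{lem:layer}, and let
\[
S=\{g^b:g\in B\cap C\text{ regular},\ b\in B\}\subset B^3.
\]
By Lemmas~\ref{lem:pivot} and~\ref{lem:regular}(3), and since
$|B^2\cap C|\lesssim|B\cap C|$, we have $|S|\gtrsim|B|$.

Let $\pi$ be the action of $G$ by left translation on the functions $G\to\CC$ that
are constant on cosets of $N$, with the counting inner product. Note that $N$ acts
trivially. Put $X=B^{2m+4}N$, so that $|X|\lesssim|BN|$ by \eqref{eq:tripling}.
Write $1_X=f+u$, where $f$ is the average of $1_X$ over cosets of $H$. Then $u$
lies in the orthogonal complement $\mathcal H$ of the $H$-fixed vectors, which is
$G$-invariant. We estimate
\[
J=\avg_{s\in S,\,v\in V}\langle\pi(s^v)1_X,1_X\rangle
=\avg_{s\in S,\,v\in V}|s^vX\cap X|
\]
in two ways.

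\emph{Lower bound.} Let $s=g^b\in S$. By \eqref{eq:central}, $Z$ centralizes $g$
modulo $N$. So for $v\in(ZYN)^b$ we have $s^v\in(g^Y)^bN\subset B^{2m+3}N$, and
then $s^vX\cap X\supset s^vBN$. These $v$ make up a proportion $\gtrsim1$ of $V$.
Therefore
\begin{equation}\label{eq:lower}
J\gtrsim|BN|\gtrsim|X|.
\end{equation}

\emph{Upper bound.} Put $L=ZN$. The set $Y^{-1}L=(ZYN)^{-1}$ is a subset of $V$ of
size $\gtrsim|V|$, so $|B^{m+1}L|\ge|BY^{-1}L|\gtrsim|BV|$. By \eqref{eq:orbit},
\begin{equation}\label{eq:fibres}
\frac{|B^6\cap L|}{|L|}\le\frac{|B^{m+7}|}{|B^{m+1}L|}\lesssim\frac{|S|}{|BV|}.
\end{equation}
Suppose $w\in\mathcal H$ is a common eigenvector of $Z$. Then
$F(x)=|\langle\pi(x)w,w\rangle|^2$ is constant on left cosets of $L$. Each coset
meeting $S$ lies in $B^3V$ and contains at most $|B^6\cap L|$ elements of $S$. By
\eqref{eq:fibres} and Corollary~\ref{cor:mixing},
\begin{equation}\label{eq:eigen}
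\avg_{s\in S}F(s)\lesssim\frac1{|BV|}\sum_{x\in B^3V}F(x)
\ll\frac{|B^4HV|}{R^{1/4}|BV|}\|w\|^4\lesssim R^{-1/4}\|w\|^4,
\end{equation}
where the last step uses \eqref{eq:tripling} and the hypothesis.

Now let $w\in\mathcal H$ be arbitrary. By \eqref{eq:central}, $\pi(Z)$ is abelian.
So $w$ is an orthogonal sum of eigenvectors $w_\psi\in\mathcal H$ belonging to
distinct linear characters $\psi$ of $Z$. Averaging over $Z$ removes the cross
terms, so \eqref{eq:eigen} and Cauchy--Schwarz give
\[
\bigl|\avg_{s\in S,\,z\in Z}\langle\pi(s^z)w,w\rangle\bigr|
=\Bigl|\sum_\psi\avg_{s\in S}\langle\pi(s)w_\psi,w_\psi\rangle\Bigr|
\lesssim R^{-1/8}\|w\|^2.
\]
Take $w=\pi(v)u$ and average over $v\in V$. Since $zv$ is uniformly distributed in
$V$, we obtain
$|\avg_{s,v}\langle\pi(s^v)u,u\rangle|\lesssim R^{-1/8}\|u\|^2$. As
$\|u\|^2\le|X|$, this gives
\begin{equation}\label{eq:upper}
J\le\|f\|^2+K^{O_n(1)}R^{-1/8}|X|.
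\end{equation}

\emph{Conclusion.} As $R$ is large, \eqref{eq:lower} and \eqref{eq:upper} give
$\|f\|^2\gtrsim|X|$. But $f$ has sum $|X|$ and satisfies
$0\le f\le|X^2\cap H|/|H|$. So $|X^2\cap H|\gtrsim|H|$, and by \eqref{eq:orbit} and
\eqref{eq:tripling}
\[
|BHN|\lesssim|BNH/H|\,|X^2\cap H|\le|BNX^2|\lesssim|BN|.\qedhere
\]
\end{proof}

\subsection{Finding a coset}

\begin{proof}[Proof of Theorem~\ref{thm:main}(3)]
We have $BHU_0=BU_0=\Gamma$. Applying Proposition~\ref{prop:descent} for
$i=0,\dots,n-1$ gives $|BH|\lesssim|B|$. By \eqref{eq:orbit},
$|A^4\cap H|\ge|B|/|BH/H|\gtrsim|H|$, and so
\[
|A^3H|\lesssim|A^3H/H|\,|A^4\cap H|\le|A^7|\lesssim|A|.
\]

Let $\pi$ be the left regular representation of $G$. Write $1_A=f+u$, where $f$ is
fixed by $H$ and $u$ is orthogonal to all $H$-fixed vectors. Since $A$ is
symmetric, the number of ways to write $g$ as a product of three elements of $A$ is
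\[
\nu(g)=\sum_{a\in A}|aA\cap gA|
=\sum_{a\in A}\langle\pi(a)f,\pi(g)f\rangle
+\sum_{a\in A}\langle\pi(a)u,\pi(g)u\rangle.
\]
The first sum on the right is constant on each coset of $H$, and the second has
mean zero on each coset. So the first sum is the mean of $\nu$ on $gH$. As $\nu$
has total mass $|A|^3$ and is supported on $A^3$, on some coset this mean is at
least $|A|^3/|A^3H|\gtrsim|A|^2$.

By Cauchy--Schwarz and Corollary~\ref{cor:mixing}, for every $g$ the second sum has
absolute value
\[
\ll|A|^{1/2}\bigl(R^{-1/4}|A^3H|\,|A|^2\bigr)^{1/2}\lesssim R^{-1/8}|A|^2.
\]
As $R$ is large, $\nu$ is positive on the whole of that coset, which therefore lies
in $A^3$. This proves (3), and with it Theorem~\ref{thm:main}.
\end{proof}

\end{document}
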